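\documentclass[twoside]{article}
\usepackage{amsmath,amssymb}
\def\O{{\cal O}}
\def\E{{\cal E}}
\def\HH{{\cal H}}
\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Pic{{\rm Pic}}
\def\Sing{{\rm Sing}}
\def\pf{\par\smallskip\noindent{\bf Proof: }}
\def\qed{\hfill\vrule height6pt width6pt depth0pt\par\smallskip}
\def\stmt#1#2{\par\vskip5pt{\sc #1} {\it #2}\par}
\def\sect#1#2{\par\vskip9pt #1. {\sc #2}. - }
\def\step#1{\par\smallskip{\it #1}}

\begin{document}

\noindent G\'eom\'etrie Alg\'ebrique / {\sl Algebraic Geometry}
\vskip 12pt
\centerline{\Large\bf Holomorphic vector bundles of rank three}
\vskip 3pt
\centerline{\Large\bf on projective fourfolds}
\vskip 10pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\footnotesize{\sl Abstract --} We study which topological vector bundles of rank 3 on a complex projective fourfold are holomorphic. On any such fourfold, twelve times an arbitrary algebraic cycle of codimension 2 is the second Chern class of a holomorphic bundle of rank 3 with $c_1=c_3=0$. Neither the rank nor the factor can be lowered. On $\P^4$, a topological bundle of rank 3 is holomorphic as soon as its Chern polynomial splits modulo 72. Hence a positive proportion of all topological types is holomorphic, and every type becomes so after pull-back by one fixed endomorphism. The bundles are obtained by smoothing the isolated singularities of sheaves attached to quadruple surfaces.\par}
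\vskip 6pt
\centerline{\bf Fibr\'es vectoriels holomorphes de rang trois}
\centerline{\bf sur les vari\'et\'es projectives de dimension quatre}
\vskip 4pt
\noindent{\footnotesize{\sl R\'esum\'e --} Sur toute vari\'et\'e projective complexe lisse de dimension 4, un cycle de codimension 2 divisible par 12 est la deuxi\`eme classe de Chern d'un fibr\'e holomorphe de rang 3. Sur $\P^4$, un fibr\'e topologique de rang 3 est holomorphe d\`es que son polyn\^ome de Chern est scind\'e modulo 72.\par}
\vskip 8pt

{\sl Version fran\c caise abr\'eg\'ee} - Nous construisons des fibr\'es de rang 3, \`a classes de Chern prescrites, en dimension 4.

\stmt{Th\'eor\`eme 1.}{Soient $X$ une vari\'et\'e projective lisse de dimension 4, $L,M\in\Pic(X)$ et $\gamma\in CH^2(X)$. Il existe sur $X$ un fibr\'e holomorphe de rang 3 dont la classe de Chern totale est $(1+L)(1+M+12\gamma)$.}
\smallskip

On r\'ealise $3\gamma$, \`a des produits de diviseurs pr\`es, par une surface localement intersection compl\`ete $Y$. Une structure quadruple sur $Y$ fournit un faisceau de rang 2 \`a singularit\'es isol\'ees, dont la somme avec $L$ se d\'eforme, en dehors de ces points, en un fibr\'e d\'efini sur tout $X$. Les polyn\^omes de Chern obtenus ont un facteur lin\'eaire. Sur $\P^4$ nous levons cette restriction.

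\stmt{Th\'eor\`eme 2.}{Un fibr\'e topologique de rang 3 sur $\P^4$ dont le polyn\^ome de Chern est produit de trois facteurs lin\'eaires unitaires modulo 72 poss\`ede une structure holomorphe.}
\smallskip

La construction est ici tordue par un pinceau sur une hypersurface. Il appara\^\i t deux sortes de points singuliers, que l'on lisse successivement. Les param\`etres sont choisis gr\^ace au th\'eor\`eme de Chebotarev.

\noindent\hbox to 5cm{\hrulefill}

\sect{1}{Notations}
All varieties are complex. Line bundles are written additively and identified with their first Chern classes. The {\it Chern polynomial} of a rank 3 bundle $E$ on $\P^4$ is
$$P_E(x):=x^3-c_1x^2+c_2x-c_3\in\Z[x],\qquad\hbox{so that}\qquad P_E(k)=-c_3(E(-k))\ .$$
On a projective fourfold with $b_1=0$ and torsion free cohomology, a topological bundle of rank 3 is determined by its Chern classes. Indeed these determine its stable class, $H^7(X,\Z)$ vanishes, and $U/U(3)$ is 6-connected with $\pi_7=\Z$ and $\pi_8=0$.

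Schwarzenberger [16] decided which topological bundles on a projective surface carry holomorphic structures. Non-algebraic surfaces were studied by B\u anic\u a and Le Potier [4], and by Teleman and Toma [18], whose Note is our starting point. In dimension 3 the question was treated in [3], [19] for $\P^3$ and in [5] for projective threefolds. Beyond this dimension few bundles of rank less than the dimension are known [13], and the recent solution of the problem on the Jouanolou device of $\P^n$ [2] does not produce bundles on $\P^n$. For rank 3 on fourfolds, the earlier results of which we are aware concern particular families: Tango's bundle [17], Vogelaar's examples [19], those of Mohan Kumar, Peterson and Rao [12], and the restrictions of Horrocks' bundles on $\P^5$ [9], [1].

We prove two general existence theorems, one on arbitrary fourfolds and one on $\P^4$. They do not give a full classification. In the first the Chern polynomial has a linear factor, and in the second a congruence is imposed.

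\sect{2}{A local model}
The model below was suggested by Horrocks' bundles [9], although no result about them is used. The use of multiple structures to construct bundles goes back to Ferrand [6].

Let $\O$ be the ring of a smooth affine variety $U$, let $(f,g)$ be a regular sequence in $\O$, and let $Y$ be the subscheme defined by $I=(f,g)$. We put
$$\HH_Y:=H^1(U\setminus Y,\O)=\O_{fg}/(\O_f+\O_g)\ .$$
A class which vanishes at the generic points of $Y$ is zero, and the classes killed by $(f^i,g^j)$ are the multiples of $1/f^ig^j$. We call $\eta\in\HH_Y$ {\it primitive} at $x\in Y$ if $\eta=1/f^4g$ for a suitable choice of generators of $I$ near $x$. For $u,v\in\O$ put
$$\eta_j=\eta_j(f,g;u,v):=\sum_{i=0}^j\frac{u^{j-i}v^i}{f^{j+1-i}g^{i+1}}=\frac{(u/f)^{j+1}-(v/g)^{j+1}}{ug-vf}\ .\eqno{(1)}$$
If $u$ is a unit, then $\eta_3=u^3/f^4g_1$ in $\HH_Y$, where $g_1=g-vf/u$. By symmetry, $\eta_3$ is primitive wherever $(u,v)\ne(0,0)$.

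Given $p,q\in\O$ and $\eta\in\O_{fg}$, glue the trivial rank 3 bundles on $\{f\ne0\}$ and $\{g\ne0\}$ by the matrix
$$T=\exp\Big(\frac{pE_{12}+qE_{23}}{fg}+\eta E_{13}\Big)=
\begin{pmatrix}1&\frac{p}{fg}&\eta+\frac{pq}{2f^2g^2}\\[2pt]0&1&\frac{q}{fg}\\[2pt]0&0&1\end{pmatrix}.\eqno{(2)}$$
The direct image of this bundle on $U$ is the reflexive sheaf
$$\E_{f,g}(p,q,\eta):=\{e\in\O_f^3\ |\ Te\in\O_g^3\}\ .$$
Since $E_{13}$ commutes with $pE_{12}+qE_{23}$, only the classes of $1/fg$ and $\eta$ in $\HH_Y$ matter. In particular, a change of generators of $I$ only multiplies $p$ and $q$ by a unit. Where this sheaf is locally free, its formation commutes with every pull-back for which $(f,g)$ remains a regular sequence.

\stmt{Lemma 1.}{Let $s\in\O$. The module $\E_{f,g}(p,q,s/f^4g)$ is free if $s=1$, and also if $p$ and $q$ are units.}
\pf Its elements are the vectors $(a/f^4,\,b/f,\,r)$ with $a,b,r\in\O$ and
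$$gb+qr\in(f),\qquad g^2a+pf^2gb+sgr+\tfrac12pqf^2r\in(f^4)\ .$$
Let $s=1$. The second condition gives $r=-ga+f^2c$, and the two conditions become $b-qa\in(f)$ and $c+pb-\frac12pqa\in(f^2)$. The solutions form a free module.

If $p,q$ are units, we rescale the basis so that $p=q=1$. Then $r=-gb+fc$ and
$$g^2(a-sb)+sfgc+\tfrac12f^2gb+\tfrac12f^3c\in(f^4)\ .$$
Solving modulo successive powers of $f$ we get $a=sb+fa_1$, then $ga_1+sc=fd$, then $b=-2d+fe$, and finally $c=-ge+fe'$. The second equation now reads $g(a_1-se)=f(d-se')$, that is, $a_1=se+fe''$ and $d=se'+ge''$. So the solutions are freely parametrized by $(e,e',e'')$.\qed

\stmt{Lemma 2.}{i) Suppose that $\dim U=4$, that $\eta$ is primitive on $Y\setminus\{x\}$, and that $p(x)q(x)\ne0$. Then $\E_{f,g}(tp,tq,\eta)$ is free at $x$ for all but finitely many $t\in\C$.\\
ii) In any dimension, $\E_{f,g}(p,q,\eta_3)$ is locally free wherever $pq\ne0$.}
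\pf i) For $t\ne0$ we have $\E_{f,g}(tp,tq,\eta)\simeq\E_{f,g}(p,q,t^{-2}\eta)$. Shrink $U$ so that $p,q$ are units, put $U^*=U\setminus\{x\}$, and consider $\E=\E_{f,g}(p,q,s\eta)$ on $U\times\C$, where $s$ is the coordinate of $\C$. By Lemma 1 it is locally free on $U^*\times\C$, and its restriction to $U^*\times0$ is trivial.

The module $H^1(U^*\times\C,\E)$ is finitely generated, by the finiteness theorem of [7, VIII]. Multiplication by $s$ is surjective on it, because $H^1(U^*,\O)=0$, and is therefore injective. So the trivialization lifts to a morphism $\O^3\to\E$. Its determinant extends to a function on $U\times\C$ without zeros on $U\times0$. This function is non-zero at $(x,s)$ for almost all $s$, which proves i).

ii) Take for $f,g,u,v$ the coordinates of $\C^4$. By the preceding argument, the locus where $\E_{f,g}(1,1,s\eta_3)$ is not free is a closed subset of the $s$-axis which misses the origin. It is invariant under $(u,v,s)\mapsto(\lambda u,\lambda v,\lambda^{-3}s)$, so it is empty. The general case follows by pull-back, with $s=1/pq$.\qed

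\stmt{Lemma 3.}{Suppose that $Y$ is smooth at $x$, that $\O\eta$ has length 4 at the generic point of $Y$, and that $h^3\eta$ generates $\O\cdot(1/fg)$ at $x$ for some $h\in I$. Then $\eta$ is primitive at $x$.}
\pf We work in the local ring at $x$. At the generic point, the ideals containing ${\rm Ann}(\eta)$ are generated modulo ${\rm Ann}(\eta)$ by powers of $h$. Let $\phi\in I$, so that $\phi h^3\eta=0$. If $\phi h^{i+1}\eta=0$ for some $i\le2$, then $\phi h^i\eta$ is killed by $I$ generically, hence everywhere. So it equals $ah^3\eta$ for some $a$, and $(\phi-ah^{3-i})h^i\eta=0$. Taking $i=2,1,0$ in turn, we get $I={\rm Ann}(\eta)+(h)$. Thus $I=(h,g')$ with $g'\eta=0$, and $\eta$ is a unit times $1/h^4g'$.\qed

\sect{3}{The case of an arbitrary fourfold}
Our first result needs no assumption on the fourfold or on the cycle.

\stmt{Theorem 1.}{Let $X$ be a smooth projective fourfold, $L,M\in\Pic(X)$ and $\gamma\in CH^2(X)$. There exists a holomorphic vector bundle $\E$ of rank 3 on $X$ with
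$$c(\E)=(1+L)(1+M+12\gamma)\quad\hbox{in}\quad CH^*(X)\ .$$
If $b_1(X)=0$ and $H^*(X,\Z)$ is torsion free, every topological bundle of rank 3 with these Chern classes admits a holomorphic structure.}
\pf The second statement follows from the first, by Section 1. Fix an ample class $H\equiv M$ modulo $3\Pic(X)$.

\step{Step 1. A triple surface.} There is a class in $K_0(X)$ with $c_1=0$ and $c_2=-\gamma$. After adding line bundles $\O(m_iH)$ to it and twisting by a multiple of $H$, we may represent it by a globally generated bundle $G$. As in [11], the degeneracy locus $S$ of ${\rm rk}(G)-1$ general sections is a smooth surface, and
$$[S]=c_2(G)=eH^2-\gamma\qquad\hbox{for some }e\in\Z\ .$$
We claim that $S$ supports a Cohen-Macaulay scheme $Z$ with the following property. Outside a finite set $P_0$, one has locally $I_S=(\ell,t)$ and $I_Z=(\ell,t^3)$. At the points of $P_0$, the ideal $I_Z$ has three generators.

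Let $N$ be the normal bundle of $S$ and $B$ a sufficiently ample line bundle on $S$. Let $y$ be a general section of $N\otimes B$, and $P_0$ its zero set. On $S\setminus P_0$, the ideals $(\ell,t^3)$ such that $\ell$ generates the kernel of $y:I_S/I_S^2\to B$ form a torsor under ${\cal H}om(\ker y,B^{\otimes2})=\det N\otimes B^{\otimes3}$. Near a point of $P_0$ write $I_S=(f,g)$, lift the components of $y$ to functions $u,v$, and put $\ell=vf-ug$. The section $(\ell)+I_S^3$ extends the torsor across this point. As $B$ is sufficiently ample, the extended torsor has a global section which differs from each of these local sections by a unit $\lambda$. Near the point considered, the corresponding ideal is generated by
$$q_1=u^2\ell+\lambda f^2,\qquad q_2=uv\ell+\lambda fg,\qquad q_3=v^2\ell+\lambda g^2 .$$
Indeed $v^2q_1-2uvq_2+u^2q_3=\lambda\ell^2$, so these functions vanish only on $S$. They generate $(q_1,f^3)$ where $u\ne0$, and $(q_3,g^3)$ where $v\ne0$. Up to sign, the $\lambda q_i$ are the maximal minors of
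$$\begin{pmatrix}\lambda g+uv^2&-\lambda f-2u^2v&u^3\\ v^3&\lambda g-2uv^2&-\lambda f+u^2v\end{pmatrix},$$
so they define a Cohen-Macaulay scheme. This proves the claim.

\step{Step 2. The line bundles.} For integers $j\gg k\gg0$, both divisible by 3, put
$$D=(4k^2+3e)H-kM,\qquad \Lambda=H+j(8kH-M)+4j^2D,$$
$$L_1=4kH+4jD,\qquad L_3=M-L_1 .$$
A direct computation gives
$$L_1L_3+4D\Lambda=12eH^2,\qquad \Lambda+D+L_1-L_3=3A\ \hbox{ with }A\in\Pic(X)\ .\eqno{(3)}$$
The class $D$ is as ample as we wish for large $k$. Once $k$ is fixed, the same holds for $\Lambda$, $A$, $\Lambda+L_1-L$ and $\Lambda+L-L_3$ when $j$ is large.

\step{Step 3. The linked surface.} Choose a general $g\in H^0(I_Z(D))$, and write $D$ also for its divisor. Then fix $j$ and choose a general $f\in H^0(I_Z(\Lambda))$. Let $Y$ be the surface linked to $Z$ by $(f,g)$. It has no component in common with $S$, and $[Y]=D\Lambda-3[S]$. By [14], $Y$ is Cohen-Macaulay and $\omega_Y$ is locally isomorphic to $I_Z/(f,g)$. By generality, $f$ and $g$ span a subspace of codimension at most 1 in every fibre of $I_Z$. So $Y$ is Gorenstein of codimension 2, hence a local complete intersection.

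Along $S\setminus P_0$ write $g=g_1\ell+g_2t^3$ and $f=f_1\ell+f_2t^3$. There $D$ is singular only along the curve $g_1=0$, and $Y$ meets this curve in the finite set $f_1g_2=0$. Together with Bertini's theorem, this shows that $D$ is normal and that $Y\cap\Sing(D)$ and $\Sing(Y)$ are finite.

\step{Step 4. The bundle.} Choose a general $v\in H^0(I_S^{13}(D+A))$. Then choose $u\in H^0(X,\Lambda+A)$ general among the sections whose divisor on $D$ has the form $4S+W$ with $W\ge0$. The divisors $W$ have no base point on the smooth part of $D$, so
$$P:=\Sing(Y)\cup\big(Y\cap\Sing(D)\big)\cup\big(Y\cap W\cap\{v=0\}\big)$$
is finite. By (3), $\eta:=\eta_3(f,g;u,v)$ is a rational section of $L_1-L_3$. We claim that its local classes lie in $\HH_Y\subset\HH_{Y\cup S}$, and are primitive on $Y\setminus P$.

Off $S$ this follows from Section 2. At a smooth point of $D$ lying on $S$, we have $f=t^3h$ and $u=t^4z$ modulo $g$, where $h$ and $z$ are equations of $Y$ and $W$ in $D$. So the first term $u^3/f^4g$ of $\eta$ equals $z^3/h^4g$. Each other term is $v$ times a class killed by $(f,g)^4\supset I_Y^4I_S^{12}$. It is therefore a combination, with coefficients in $I_S$, of classes killed by $I_Y^4$. It follows that $\eta$ vanishes at the generic points of $S$, so it lies in $\HH_Y$. It also follows that $h^3\eta=(z^3+z')/hg$ with $z'\in I_S$. Lemma 3 now proves the claim.

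Choose general sections $\phi$, $h_1$, $h_2$ of $I_Z(D)$, $\Lambda+L_1-L$, $\Lambda+L-L_3$. The class $\phi/fg$ is killed by $I_Y$. At the points of $P$ it generates the module $I_Z/(f,g)$ of such classes, and $h_1h_2\ne0$. For $t\in\C$, the matrix (2) with $p=t\phi h_1$ and $q=t\phi h_2$ is an automorphism of $L_1\oplus L\oplus L_3$ over $\{fg\ne0\}$. It defines a bundle on $X\setminus(Y\cup S)$, whose direct image on $X$ we denote by $\E_t$.

On $S\setminus Y$ the classes $\phi/fg$ and $\eta$ vanish, so $\E_t$ is locally free there. Near $Y$ it is a sheaf of the type studied in Section 2, for the ideal $I_Y$. By Lemma 1, the $\E_t$ form a vector bundle on $(X\setminus P)\times\C$. By Lemma 2, $\E_t$ is a vector bundle on all of $X$ for general $t$.

On $X\setminus P$ we have $\E_0=V\oplus L$, where $V$ has rank 2 and determinant $M$. The bundle $V(-L_1)$ has a section whose zero scheme is defined by ${\rm Ann}(\eta)$. By (3),
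$$c_2(V)=L_1L_3+4[Y]=L_1L_3+4D\Lambda-12[S]=12\gamma\ .$$
Chern classes are constant in a family over $\C$, and removing $P$ does not change $CH^i$ for $i\le3$. So $\E_t$ has the required Chern classes.\qed

{\sc Remark 1:} {\it The Chern classes of rank 3 bundles are Zariski dense in the space of triples of algebraic cohomology classes.} Indeed, by the hard Lefschetz theorem, the map $(L,M,\gamma)\mapsto(c_1,c_2,c_3)$ has invertible differential at $(0,0,H^2)$.

\vskip3pt
{\sc Remark 2:} {\it For every ample $H$ there are $H$-stable bundles of rank 3 with $c_1=c_3=0$ and $c_2\equiv12\gamma$ modulo $\Z H^2$.} To see this, repeat the proof with $L=0$, $L_3=-L_1=3H$, $D=dH$ and $\Lambda=nH$, where $n\gg d\gg0$ are divisible by 3. Both $\E_t$ and its dual are filtered with quotients contained in $\O(-3H)$, $I_Y$ and $I_Y(3H)$. A rank 1 subsheaf of non-negative degree in either of them would give a divisor of degree at most $3H^4$ containing $Y$. This would force $\deg Y\le3dH^4$, which is false for large $n$.

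\vskip3pt
{\sc Remark 3:} The constant 12 is optimal, since a topological bundle of rank 3 on $\P^4$ with $c_1=c_3=0$ satisfies $12\,|\,c_2(c_2+1)$ [13].

The rank is optimal too, as the following use of the Bianchi identity for the Atiyah class [10] shows. Let $V$ have rank 2 and $c_1=0$ on a complex torus. Let $\alpha,\beta\in H^1({\cal E}nd_0V)$ be the contractions of its Atiyah class with two constant vector fields. That identity gives $\alpha^2=\alpha\beta+\beta\alpha=0$, and the Cayley-Hamilton theorem gives $\alpha\beta-\beta\alpha={\rm Tr}(\alpha\beta)\,{\rm id}$. Hence ${\rm Tr}(\alpha\beta)^2=0$. So the contraction of $c_2(V)$ with the two fields has square zero in $H^4(\O)$. On a product of four elliptic curves with point classes $h_i$, the fields $\partial_1+\partial_3$ and $\partial_2+\partial_4$ show that no non-zero multiple of $h_1h_2+h_3h_4$ is of the form $c_2(V)$.

\sect{4}{Bundles attached to pencils}
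To reach irreducible Chern polynomials, we let the direction of the extension class vary in a pencil along $Y$. The singular points can then no longer be smoothed by a single cocycle. We smooth them on two affine charts, and extend the deformations by clearing denominators.

Let $R$ be a noetherian domain graded by an abelian group, and let $s$ be a homogeneous variable. Modules are graded and finitely generated. A {\it deformation} of an $R$-module $M_0$ is an $R[s]$-module $M$ without $s$-torsion, with an isomorphism $M/sM\simeq M_0$. It is {\it constant} if it is isomorphic to $M_0[s]$. If $M_0$ is free at a point $x$, then $M$ is free at $(x,0)$.

\stmt{Lemma 4.}{Let $\theta,\theta'\in R$ be homogeneous, and let $M'$ be a deformation of $(M_0)_\theta$. For $N\gg0$ there is a deformation $M$ of $M_0$ such that $M_\theta$ is the pull-back of $M'$ by $s\mapsto\theta^Ns$. If $M'_{\theta'}$ is constant, we can arrange that $M_{\theta'}$ is constant.}
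\pf Choose generators of $M'$ whose classes modulo $s$ come from a generating system of $M_0$. The module of their relations is a deformation of the localized module of relations of that system. Repeating this twice, we obtain matrices $d_1(s)$, $d_2(s)$ over $R_\theta[s]$ with $d_1d_2=0$ and ${\rm coker}\,d_1=M'$. Their constant terms are defined over $R$ and begin a free resolution of $M_0$.

After the substitution $s\mapsto\theta^Ns$, both matrices are defined over $R[s]$. Let $M$ be the cokernel of the new $d_1$. If $sx=d_1y$, then $y(0)=d_2(0)z$ for some $z$, so $y-d_2z=sy'$ and $x=d_1y'$. Hence $M$ has no $s$-torsion.

Suppose that $M'_{\theta'}$ is constant. A trivialization and its inverse are given by matrices $1+sA$, $1+sA'$ over $R_{\theta\theta'}[s]$. As there is no $s$-torsion, they satisfy identities
$$(1+sA)d_1(0)=d_1(s)(1+sB),\qquad(1+sA')d_1(s)=d_1(0)(1+sB'),$$
$$(1+sA')(1+sA)=1+s\,d_1(0)C,\qquad(1+sA)(1+sA')=1+s\,d_1(s)C' .$$
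For large $N$, the substitution removes $\theta$ from all the denominators in these identities.\qed

\stmt{Proposition.}{There is an absolute constant $C$ with the following property. Let $D=\{g=0\}\subset\P^4$ be a hypersurface of degree $\delta$ with isolated singularities. Let $a_j,b_j$ $(1\le j\le16)$ be forms, not divisible by $g$, with finitely many common zeros on $D$. Suppose that the quotients $a_j/b_j$ all have the same degree $\beta$ and the same restriction to $D$. Let $\Gamma$ be the degree of the polar divisor of this restriction. Let $k_1,k_2,k_3,n$ be integers with
$$k_2-k_1=3\beta,\qquad n+\delta+k_1-k_3\equiv0\pmod 3,\qquad n\ge CJ,$$
where $J=\max(\delta,\deg a_j,\deg b_j,|k_1-k_3|)$. Then there is a holomorphic bundle of rank 3 on $\P^4$ with Chern polynomial}
$$(x-k_1)(x-k_2)(x-k_3)+4n\delta(x-k_2)-12n\Gamma\ .\eqno{(4)}$$
\pf We carry out the construction once, with indeterminate coefficients, and specialize at the end. This is why $C$ is absolute.

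\step{Step 1. A sheaf with singularities in codimension 4.} Treat $a_j,b_j,g$ as indeterminates, and put
$$R_0=\C\big[a_j,\,b_j,\,g,\,(a_ib_j-a_jb_i)/g\big],\qquad R=R_0[f,y,z_j,w_j,w_0,h_1,h_2]\ .$$
Inverting any one of $a_j$, $b_j$, $g$ turns $R_0$ into a localized polynomial ring having $g$ among its variables. Put
$$u=\sum b_jz_j,\quad u'=\sum a_jz_j,\quad\sigma=\sum b_j^3w_j,\quad\sigma'=\sum a_j^3w_j+gw_0,\quad v=\sigma y\ .$$
We grade $R$ by the free abelian group on the symbols $\deg b_j,\beta,\delta,n,\alpha,\mu,J$. Writing $k=3\alpha-n-\delta$, we require the elements above to be homogeneous, with
$$\deg a_j=\deg b_j+\beta,\quad\deg g=\delta,\quad\deg f=n,\quad\deg u=n+\alpha,$$
$$\deg v=\delta+\alpha,\quad\deg\sigma=\mu,\quad\deg h_1=3\beta+3J,\quad\deg h_2=k+3J\ .$$
All the constructions below are homogeneous.

Let $W\subset{\rm Spec}\,R$ be the complement of the common zeros of $f,g$ and all $a_j,b_j$. The subscheme ${\bf Y}=\{f=g=0\}$ of $W$ is smooth, and $W$ is smooth along it. Define
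$$\xi_1=\eta_3(f,g;u,v),\qquad \xi_2=\frac{u'^3}{f^4g}+\frac{\sigma'}{\sigma}\sum_{i=1}^3\frac{u^{3-i}v^i}{f^{4-i}g^{i+1}}\ .$$
Both lie in $R_{fg}$, since $\sigma$ divides $v$. They define an extension of $\O$ by $\O^2$ on $W\setminus{\bf Y}$. Let ${\cal F}$ be its direct image on $W$. Since $\sigma u'^3\equiv\sigma'u^3$ modulo $g$, we have
$$\sigma\xi_2=\sigma'\xi_1\quad\hbox{in}\quad\HH_{\bf Y}\ .\eqno{(5)}$$
So $\xi_1$ and $\xi_2$ have the same annihilator, which has generic colength 4. Moreover
$$f^3\xi_1=u^3/fg,\qquad g^3\xi_1=v^3/fg,\qquad f^3\xi_2=u'^3/fg\ .$$
Put $\Sigma={\bf Y}\cap\{u=u'=v=0\}$. By Lemma 3, at each point of ${\bf Y}\setminus\Sigma$ one of the $\xi_i$ is primitive, and the other is then a multiple of it. By Lemma 1, ${\cal F}$ is locally free on $W\setminus\Sigma$.

We shall use the smooth affine open subsets $U_1=\{b_1\ne0\}$ and $U_2=\{\sigma'\ne0\}$ of $W$.

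\step{Step 2. The first deformation.} On $U_1$ write $\sigma'=\rho\sigma+g\kappa$, where $\rho=a_1^3/b_1^3$ and $\kappa$ is regular. Then $\xi_2=\rho\xi_1+\kappa y\,\eta_2(f,g;u,v)$ in $\HH_{\bf Y}$. So ${\cal F}|_{U_1}$ is defined by the pair of classes $(\eta_3,\kappa y\eta_2)$.

The key point is that the pairs $(f,g)$ and $(u,v)$ can be exchanged. Put $\bar\eta=\eta_3(u,v;f,g)$. We claim that
$${\cal F}|_{U_1}\simeq\E_{u,v}(0,\kappa y,\bar\eta)\ .\eqno{(6)}$$
Let $\ell=ug-vf$, and let $\tau=u/f=v/g$, a rational function on the irreducible hypersurface $\{\ell=0\}\subset U_1$. A section of the dual of ${\cal F}|_{U_1}$ consists of $\lambda_1,\lambda_2\in\O$, $\lambda_f\in\O_f$ and $\lambda_g\in\O_g$, with $\lambda_f-\lambda_g=\lambda_1\eta_3+\lambda_2\kappa y\eta_2$. By (1), this says that
$$\ell\lambda_f-\lambda_1(u/f)^4-\lambda_2\kappa y(u/f)^3=\ell\lambda_g-\lambda_1(v/g)^4-\lambda_2\kappa y(v/g)^3 .$$
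The common value $\lambda_0$ is a regular function. Hence the dual of ${\cal F}|_{U_1}$ is
$$\{(\lambda_0,\lambda_1,\lambda_2)\in\O^3\ |\ \lambda_0+\lambda_1\tau^4+\lambda_2\kappa y\,\tau^3=0\ \hbox{ on }\ \ell=0\}\ .$$
The same computation for the pair $(\bar\eta,\kappa y/uv)$ gives the equation $\lambda_0+\lambda_1\tau^{-4}+\lambda_2\kappa y\,\tau^{-1}=0$. Multiplying it by $\tau^4$ and exchanging $\lambda_0$ with $\lambda_1$ proves (6).

Consider on $U_1\times\C$ the reflexive sheaf
$$M'=\E_{u,v}(sy,\kappa y,\bar\eta),\qquad\deg s=\mu-\delta-k-3\beta\ .$$
By Lemmas 1 and 2, it is locally free outside $\Sigma\times\C$, and also wherever $sy\kappa\ne0$. By (6), $M'/sM'$ is a subsheaf of ${\cal F}|_{U_1}$, equal to it outside $\Sigma$.

The deformation $M'$ is constant over $\{\sigma\ne0\}$, because $y/uv=1/u\sigma$ is a coboundary there. It is constant over $\{g\ne0\}$, where it is free by Lemma 1. These two open sets cover $U_1\cap U_2$. So $M'$ is constant over $U_1\cap U_2$, by Quillen's patching theorem [15, Theorem 1], whose proof respects gradings. In particular $M'/sM'$ is reflexive there, hence equal to ${\cal F}$.

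We can therefore choose a graded $R$-module $M_0$ which equals $M'/sM'$ on $U_1$, and ${\cal F}$ on $U_2\cup(W\setminus\Sigma)$. Lemma 4, with $\theta=b_1$ and $\theta'=\sigma'$, gives an integer $N_1$ and a deformation $M_1$ of $M_0$. Over $U_1$ it is $M'$ with $s$ replaced by $b_1^{N_1}s$. Over $U_2$ it is ${\cal F}[s]$.

\step{Step 3. The second deformation.} On $U_2$, (5) shows that $\xi_1$ is a multiple of $\xi_2$. So $\xi_2$ is primitive outside $\Sigma$, and ${\cal F}|_{U_2}\simeq\E_{f,g}(0,0,\xi_2)$. With a new variable $s'$ of degree $n+\delta-3J$, consider on $U_2\times\C^2$ the sheaf
$$M''=\E_{f,g}(s'h_1,s'h_2,\xi_2)\ .$$
It is locally free outside $\Sigma\times\C^2$, and $M''/s'M''$ is a submodule of $(M_1)_{\sigma'}$. Let $\tilde M_1$ be its inverse image in $M_1$. Then $\tilde M_1=M_1$ except over the closure $\Sigma'$ of $\Sigma\cap U_2$. On $\Sigma\cap U_1\cap U_2$ we have $\sigma\ne0$, hence $y=0$. Therefore
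$$\Sigma'\cap U_1\subset\{y=0\}\ .\eqno{(7)}$$
Lemma 4, applied over $R[s]$ with $\theta=\sigma'$, gives an integer $N_2$ and a deformation $M_2$ of $\tilde M_1$. Over $U_2$ it is $M''$ with $s'$ replaced by $\sigma'^{N_2}s'$.

The integers $N_1,N_2$ are absolute constants. The two substitutions lower the degrees of $s$ and $s'$ by $N_1\deg b_1$ and $N_2(\mu+3\beta)$.

\step{Step 4. Specialization.} Give the symbols their numerical values, with $k=k_1-k_3$, $\alpha=(n+\delta+k)/3$ and $\mu=(N_1+6)J$. If $C$ is large enough and $n\ge CJ$, then all the variables $f,y,z_j,w_j,w_0,h_i,s,s'$ have non-negative degree. Replace $a_j,b_j,g$ by the given forms, and $f,y,z_j,w_j,w_0,h_i$ by general forms. Replace $s,s'$ by $\varepsilon s_0,\varepsilon's_0'$, where $s_0,s_0'$ are general forms and $\varepsilon,\varepsilon'\in\C$. The graded modules above define sheaves on $\P^4$. We keep the names $U_1,U_2$ for the inverse images of these open sets.

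The form $f$ does not vanish at the common zeros of $g,a_j,b_j$, so $\C^5\setminus0$ is mapped to $W$. The surface $Y=\{f=g=0\}\subset\P^4$ is smooth. On it we can write $(a_j,b_j)=\theta_j\cdot(\bar a,\bar b)$, where $\bar a,\bar b$ are sections of line bundles without common zero, and the $\theta_j$ have no common zero either. Then on $Y$
$$(u',u)=z\,(\bar a,\bar b),\quad(\sigma',\sigma)=w\,(\bar a^3,\bar b^3),\qquad z=\sum\theta_jz_j,\quad w=\sum\theta_j^3w_j\ .$$
Here $z$ and $w$ are general members of linear systems without base points. So the inverse image of $\Sigma$ is the finite set $P=\{z=w\bar by=0\}\subset Y$. Put $P_1=\{z=w=0\}$ and $P_2=P\setminus P_1$. Note that $\kappa-w_0$ does not depend on $w_0$. By generality,
$$b_1y\kappa s_0\ne0\ \hbox{ and }\ \sigma'=0\ \hbox{ on }P_1,\qquad\sigma'h_1h_2s_0'\ne0\ \hbox{ on }P_2\ .$$

Consider first the compact set $K=\P^4\setminus U_2$. For $\varepsilon\ne0$, the module $M_1$ is free at the points lying over $K\cap U_1$, by Step 2. The compact set $K\setminus U_1$ misses $P$, so $M_1$ is free over it when $\varepsilon$ is small. Fix such an $\varepsilon\ne0$. By (7), $\tilde M_1=M_1$ over $K$. So $M_2$ is free over $K$ when $\varepsilon'$ is small.

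On $U_2\setminus P_2$, the sheaf defined by $M_2$ is the vector bundle
$$\E_{f,g}(\varepsilon'\sigma'^{N_2}s_0'h_1,\ \varepsilon'\sigma'^{N_2}s_0'h_2,\ \xi_2)\ .$$
By Lemma 2, it extends to a vector bundle across $P_2$ for general $\varepsilon'$. We have thus obtained a vector bundle on $\P^4$.

On a hyperplane missing $P$, it is a deformation of the bundle defined by ${\cal F}$. So it remains to compute the Chern polynomial of the latter. After a twist, ${\cal F}$ is given on $\P^4\setminus P$ by an extension
$$0\to\O(k_1)\oplus\O(k_2)\to{\cal F}\to I_{Y'}(k_3)\to0\ ,$$
where $Y'$ is a local complete intersection of multiplicity 4 along $Y$. Hence $P_{\cal F}(x)-\prod(x-k_i)$ is linear, with leading coefficient $4n\delta$. The section $\O(k_2)\to{\cal F}$ has no zero where $\xi_1$ is primitive. Where $\xi_2$ is primitive and $\xi_1=h\xi_2$, its zero scheme is $Y'\cap\{h=0\}$, and $h|_Y=(\bar b/\bar a)^3$. This is a curve of degree $4\cdot3\cdot n\Gamma$. So $P_{\cal F}(k_2)=-12n\Gamma$, which gives (4).\qed

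\sect{5}{The case of $\P^4$}
We now show that the polynomials (4) fill entire congruence classes.

\stmt{Theorem 2.}{Let $E$ be a topological vector bundle of rank 3 on $\P^4$. If $P_E$ is a product of three monic linear factors modulo 72, then $E$ admits a holomorphic structure. In particular:\\
i) all integers $c_1,c_2,c_3$ with $c_2\equiv c_3\equiv0\pmod{72}$ are the Chern classes of a holomorphic bundle of rank 3;\\
ii) the pull-back of any topological bundle of rank 3 by the map $(x_i)\mapsto(x_i^{12})$ admits a holomorphic structure.}
\pf Statements i) and ii) follow from the first one and from the existence of topological bundles with the Chern classes in i), which the proof also gives. We show that every monic cubic $P=x^3-c_1x^2+c_2x-c_3$ which splits modulo 72 is the Chern polynomial of a holomorphic bundle. If $P$ has a multiple root, its roots are integers and a sum of line bundles will do. So we assume that the roots are distinct. We need two auxiliary facts.

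\smallskip
A. {\it Let $\delta,e,\gamma$ be positive integers with $\delta\ge4e$, $\frac34e^2<\gamma<e^2$ and $\gamma$ even. For every $m\ge1$ there are $D,a_j,b_j$ as in the Proposition, with $\deg D=\delta$, $\beta=m(\delta-e)$, $\Gamma=m\gamma$ and $\deg a_j,\deg b_j\le2m\delta$.}
\smallskip

Write $4(e^2-\gamma)=j_1^2+\dots+j_4^2$ with $j_i\equiv e$ modulo 2. For even $e$ this is Lagrange's theorem. For odd $e$ the left side is 4 modulo 8, and we take $j_4=1$ and use the three squares theorem. We have $|j_i|<e$. Let $u_i,v_i$ be general forms of degrees $(e\pm j_i)/2$. The four surfaces $S_i=\{u_i=v_i=0\}$ meet pairwise in finite sets, and their degrees add up to $\gamma$.

Let $g$ be a general form of degree $\delta$ in the product of their ideals, and write $g=g_iu_i+g_i'v_i$. Then $g_i$ and $g_i'$ have finitely many common zeros on $S_i$, and $D=\{g=0\}$ has isolated singularities. On $D$ put
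$$r=\sum_i g_i/v_i=-\sum_i g_i'/u_i\ .$$
The two sums agree term by term. So $r$ has degree $\delta-e$ and polar divisor $\sum S_i$. Let $b_j$ run through the 16 products obtained by choosing one factor in each pair $\{u_i,v_i\}$. Each $rb_j$ is the restriction of a form $a_j$. A common zero of all these forms on $D$ lies on two of the $S_i$, or is a common zero of $g_i,g_i'$ on $S_i$. The $m$-th powers of the $a_j,b_j$ satisfy A.

\smallskip
B. {\it Let $q\ge1$, let $\theta\in(\Z/q)^2$, and let $\Omega\subset{\mathbb R}^2$ be open and non-empty. There are arbitrarily large $\nu\equiv1$ modulo $q$, and integers $(k_1,k_2)\equiv\theta$ modulo $q$, such that $(k_1,k_2)/\nu\in\Omega$ and $(x-k_1)(x-k_2)$ divides $P$ modulo $\nu$.}
\smallskip

This is a weak form of the equidistribution of roots of congruences, compare [8]. Let $F$ be the splitting field of $P(x)(x^q-1)$. Fix a large integer $T$, and distinct primes $p_1,\dots,p_{2T}>T^2$ which split completely in $F$ and do not divide the discriminant of $P$. Modulo each $p_j$ choose two ordered pairs of distinct roots of $P$. We require them to differ only in the first coordinate if $j\le T$, and only in the second if $j>T$. Let $\Delta_j\ne0$ be the difference in that coordinate.

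The field $F$ is unramified at the $p_j$, so it is linearly disjoint from the cyclotomic field of conductor $\prod p_j$. By Chebotarev's theorem there are arbitrarily large primes $p$, split completely in $F$, such that $\nu=p\prod p_j$ satisfies
$$t_j:=\lfloor p_j/T\rfloor\,q\nu/p_j\equiv\Delta_j\pmod{p_j}\qquad\hbox{for all }j\ .$$
Note that $\nu\equiv1$ modulo $q$. Choose $(k_1,k_2)$ congruent to $\theta$ modulo $q$, to a pair of distinct roots modulo $p$, and to the first chosen pair modulo each $p_j$. Adding $t_j$ to the appropriate coordinate switches to the second pair modulo $p_j$, and preserves the other congruences. It moves that coordinate of $(k_1,k_2)/\nu$ by an amount between $q/T-q/T^2$ and $q/T$. We may also add multiples of $q\nu$. So we can come within $2q/T$ of any point of ${\mathbb R}^2$ in both coordinates. This proves B.

\smallskip
We now choose the parameters. Let $m>3$ be a large prime modulo which $P$ has a root, and let $q=72m$. We impose the following conditions on $k_1,k_2$, and put $k_3=c_1-k_1-k_2$.

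\smallskip
1. Modulo 8, $P\equiv\prod(x-k_i)$.

2. Modulo $m$, $k_1\equiv k_2$ is a root of $P$.

3. If $P$ has a triple root modulo 3, we require $P\equiv\prod(x-k_i)$ modulo 9, and we put $n=3\nu$. Otherwise $P$ has two roots of the form $\rho,\rho+1$ modulo 3. We then require $k_1\equiv k_2\equiv\rho$ modulo 3, and we put $n=\nu$.
\smallskip

For $\nu,k_1,k_2$ as in B, define $\delta$, $\gamma$ and $e$ by
$$P(x)=\prod(x-k_i)+4n\delta(x-k_2)-12nm\gamma,\qquad k_2-k_1=3m(\delta-e)\ .\eqno{(8)}$$
The conditions above show that $\delta,\gamma,e$ are integers and that $\gamma$ is even. They also give $n+\delta+k_1-k_3\equiv0$ modulo 3. Indeed, in the case of a triple root, 3 divides $n$, $\delta$ and $k_1-k_3$. In the other case, let $\rho'$ be the third root. Then $n\equiv1$, $k_3\equiv\rho'+1$ and $\delta\equiv P'(\rho)\equiv\rho'-\rho$ modulo 3.

It remains to choose $\Omega$. Put $\tau=26^{-1/3}$ and $\lambda=5(1-\tau)/\big(3(1+\tau+\tau^2)\big)$. Suppose that $n\to\infty$ and $(k_1,k_2)/n\to-(\lambda/m)(1,\tau)$. By (8),
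$$\delta\sim\frac{\lambda^2(1+\tau+\tau^2)}{4}\,\frac n{m^2},\qquad\delta-e\sim\frac{\lambda(1-\tau)}{3}\,\frac n{m^2},\qquad\gamma\sim\frac{\lambda^3\tau^3}{12}\,\frac{n^2}{m^4}\ .$$
It follows that $e/\delta\to1/5$ and $\gamma/e^2\to4/5$. So the hypotheses of A hold when $n$ is large and $(k_1,k_2)/n$ is close enough to its limit, and B provides such triples. Moreover
$$J\le\max(2m\delta,|k_1-k_3|)\le C'n/m$$
for an absolute constant $C'$. If $m$ was chosen greater than $CC'$, the Proposition applies to the data given by A. By (8), the resulting bundle has Chern polynomial $P$.\qed

{\sc Remark 4:} We have not tried to optimize the modulus 72. Some congruence is inherent in the method, since the polynomials (4) split modulo 12. The Chern polynomial of Tango's bundle does not, so the existence problem in its congruence class is not settled here.

\parindent0cm
\vspace{0.4cm}
{\bf References}\vskip 7pt
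{\small

[1] Ancona, V., Ottaviani, G.: {\it The Horrocks bundles of rank three on $\P^5$}, J. Reine Angew. Math. 460 (1995), 69-92.

[2] Asok, A., Bachmann, T., Hopkins, M. J.: {\it Algebraic vs. analytic: a survey}, arXiv:2607.26190.

[3] Atiyah, M. F., Rees, E.: {\it Vector bundles on projective 3-space}, Invent. Math. 35 (1976), 131-153.

[4] B\u anic\u a, C., Le Potier, J.: {\it Sur l'existence des fibr\'es vectoriels holomorphes sur les surfaces non-alg\'ebriques}, J. Reine Angew. Math. 378 (1987), 1-31.

[5] B\u anic\u a, C., Putinar, M.: {\it On complex vector bundles on projective threefolds}, Invent. Math. 88 (1987), 427-438.

[6] Ferrand, D.: {\it Courbes gauches et fibr\'es de rang 2}, C. R. Acad. Sci. Paris 281 (1975), 345-347.

[7] Grothendieck, A.: {\it Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux} (SGA 2), North-Holland, 1968.

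[8] Hooley, C.: {\it On the distribution of the roots of polynomial congruences}, Mathematika 11 (1964), 39-49. See also Kowalski, E., Soundararajan, K.: {\it Equidistribution from the Chinese Remainder Theorem}, Adv. Math. 385 (2021), 107776.

[9] Horrocks, G.: {\it Examples of rank three vector bundles on five-dimensional projective space}, J. London Math. Soc. 18 (1978), 15-27.

[10] Kapranov, M.: {\it Rozansky-Witten invariants via Atiyah classes}, Compositio Math. 115 (1999), 71-113.

[11] Kleiman, S.: {\it Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IHES 36 (1969), 281-297.

[12] Mohan Kumar, N., Peterson, C., Rao, A. P.: {\it Construction of low rank vector bundles on $\P^4$ and $\P^5$}, J. Algebraic Geom. 11 (2002), 203-217.

[13] Okonek, C., Schneider, M., Spindler, H.: {\it Vector bundles on complex projective spaces}, Birkh\"auser, 1980.

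[14] Peskine, C., Szpiro, L.: {\it Liaison des vari\'et\'es alg\'ebriques I}, Invent. Math. 26 (1974), 271-302.

[15] Quillen, D.: {\it Projective modules over polynomial rings}, Invent. Math. 36 (1976), 167-171.

[16] Schwarzenberger, R. L. E.: {\it Vector bundles on algebraic surfaces}, Proc. London Math. Soc. 11 (1961), 601-622.

[17] Tango, H.: {\it An example of indecomposable vector bundle of rank $n-1$ on $\P^n$}, J. Math. Kyoto Univ. 16 (1976), 137-141.

[18] Teleman, A., Toma, M.: {\it Holomorphic vector bundles on non-algebraic surfaces}, C. R. Math. Acad. Sci. Paris 334 (2002), 383-388; arXiv:math/0201236.

[19] Vogelaar, J. A.: {\it Constructing vector bundles from codimension-two subvarieties}, Thesis, Leiden, 1978.

}

\end{document}
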